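\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\al}{\alpha}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}

\begin{document}

\title{Wonderful varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an adjoint semisimple group of any type over an algebraically closed field of characteristic $p$, with $p\neq2$ unless $G$ is simply laced. We prove that separable wonderful $G$-varieties are classified by Luna's spherical systems; for $p=2$ the systems containing twice a simple root must be omitted. Every complex wonderful $G$-variety has a wonderful model over $\Z[1/2]$, and the separable varieties are exactly those which lift to characteristic zero.
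\end{abstract}

\maketitle

\section{Introduction}

Over $\C$, wonderful varieties are classified by combinatorial objects called \emph{spherical systems}. Luna proved this in type $\mathsf A$ (\cite{L01}), and Bravi and Pezzini in types $\mathsf A$ and $\mathsf D$ (\cite{BP05}). For arbitrary groups uniqueness is due to Losev (\cite{Lo09}), and the proof of existence was completed in \cite{BP16}; another approach is proposed in \cite{CF}.

Here we extend the classification to positive characteristic, for groups of all types (Theorem~\ref{main}). We also show that it is realized by smooth projective schemes over $\Z[1/2]$, and in many cases over $\Z$ (Theorem~\ref{models}).

In characteristic $p$, wonderful compactifications and their integral models have been constructed for groups and symmetric spaces (\cite{St87}, \cite{F97}, \cite{DS99}, \cite{BS25}). Knop has classified the spherical subgroups of corank one (\cite{Kn14b}), and Knop and R\"ohrle the connected reductive ones (\cite{KR15}, \cite{KR26}). In \cite{Kn14a} Knop establishes the basic relations among roots and colours and proposes a preliminary notion of $p$-spherical system. We know of no earlier classification in arbitrary rank which includes nonreductive isotropy groups.

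Frobenius twists produce wonderful varieties whose invariants violate Luna's axioms, so a separability hypothesis is necessary. Ours is sharp: it holds if and only if the variety lifts to characteristic zero (Theorem~\ref{lift}). We do not classify the inseparable varieties, and we do not treat $p=2$ for groups with multiple bonds.

The colours map a wonderful variety to a product of projective spaces. The Taylor coefficients of this map satisfy a triangular system of equations with integral coefficients, and we show that its linear part does not degenerate modulo $p$. This gives uniqueness in characteristic $p$, and it forces the complex solution to be integral. The kernels which occur are analogues of the tangent spaces to the moduli schemes of Alexeev and Brion (\cite{AB05}), studied in characteristic zero in \cite{CF}, \cite{BVS16} and \cite{ACF18}. The idea of deducing uniqueness from such tangent spaces comes from these works. From the complex classification we use existence, but not uniqueness.

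\section{The classification of separable wonderful varieties}

\subsection{Wonderful varieties}

Let $G$ be a split adjoint semisimple group over $\Z$, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$, simple roots $S$ and positive roots $\Phi^+$. Base changes are denoted by the same letters. Line bundles and modules are acted on by the simply connected cover of $G$. We write $e_\beta,f_\beta$ for Chevalley root vectors of weights $\pm\beta$, $f_\beta^{(n)}$ for divided powers, and $\omega_\al$ for fundamental weights. Connected subdiagrams are numbered as in Bourbaki.

The field $k$ is algebraically closed of characteristic $p\geq0$, and \emph{we always assume $p\neq2$ if $G$ is not simply laced}. The letter $q$ denotes a power of $p$, possibly $1$; if $p=0$ then $q=1$.

\begin{definition}
A $G$-variety $X$ over $k$ is \emph{wonderful} of rank $r$ if:
\begin{itemize}
\item[-] it is smooth and complete, and has a dense $B$-orbit;
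\item[-] the complement of its open $G$-orbit consists of $r$ smooth prime divisors with normal crossings, whose $2^r$ partial intersections are the $G$-orbit closures.
\end{itemize}
\end{definition}

Over $\C$ the dense $B$-orbit is automatic (\cite{L96}). Let $z$ be the unique $B^-$-fixed point of $X$, and $Z=G.z$ the closed orbit. The \emph{spherical roots} are the $T$-weights of $T_zX/T_zZ$; they form a set $\Sigma$.

\begin{definition}
We call $X$ \emph{separable} if the isotropy group scheme $G_z$ is smooth and no spherical root has the form $p^m\al$ with $m\geq1$ and $\al\in S$.
\end{definition}

This is no restriction if $p=0$. For $X$ separable, $G_z$ is the parabolic subgroup $P^-\supset B^-$ attached to a subset $I\subset S$, usually denoted by $S^p$. Let $P^u\subset U$ be the unipotent radical of the opposite parabolic subgroup. Its set of roots is $\Phi^u=\Phi^+\setminus\Z I$.

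Let $\eta$ be a dominant cocharacter. Exactly one component of $X^\eta$, the \emph{source}, has an open attracting set. The source is smooth, and this open set is a bundle of affine spaces over it (\cite{BB73}). The source is fixed pointwise by the root subgroups of $U^-$ on which $\eta$ acts nontrivially (\cite[\S4]{Kn14a}).

\begin{lemma}\label{cell}
Let $X$ be separable. The set $\Sigma$ is linearly independent and contained in $\N S$. There is a $B$-stable open set $X_0\cong P^u\times\Aff^\Sigma$ containing $z=(1,0)$, where $P^u$ acts on the first factor and $\Aff^\Sigma$ is $T$-stable. The coordinate $t_\sigma$ of $\Aff^\Sigma$ is a $B$-eigenfunction of weight $-\sigma$, and is an equation on $X_0$ of a $G$-stable divisor $X_\sigma$.
\end{lemma}

\begin{proof}
For $\eta$ regular the source is fixed by $U^-$. Its only $T$-fixed point is therefore $z$, so it equals $\{z\}$. Hence all weights of $T_zX$ lie in $\N S\setminus\{0\}$, and the attracting set $X_0$ of $z$ is an open $B$-stable affine space. The equations $t_\sigma$ of the $G$-stable divisors are $B$-eigenfunctions. Their weights are independent because $B$ has a dense orbit.

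Complete the $t_\sigma$ to a system of coordinates consisting of $T$-eigenfunctions, and let $\Aff^\Sigma$ be the zero set of the new ones. The map $P^u\times\Aff^\Sigma\to X_0$ is $T$-equivariant. As $G_z$ is smooth, it is an isomorphism on tangent spaces at the origin. By the graded Nakayama lemma it is an isomorphism.
\end{proof}

We call $X_0$ the \emph{cell}. It meets every $G$-orbit in a single $B$-orbit.

\subsection{Relations between spherical roots and colours}

The \emph{colours} of $X$ are the prime divisors stable under $B$ but not under $G$. They are the components of $X\setminus X_0$, so they form a basis $\Delta$ of $\Pic X$. The canonical section $s_D$ of a colour $D$ is a $B$-eigenvector. Its weight $\lambda_D$ is dominant, nonzero and orthogonal to $I$. We say that $\al\in S$ \emph{moves} $D$ if $\pair{\lambda_D}{\al}>0$. Define $\rho(D)\colon\Z\Sigma\to\Z$ by
\[
\operatorname{div}t_\sigma=X_\sigma-\sum_D\rho(D)(\sigma)D.
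\]
The canonical section of $X_\sigma$ is invariant, so
\begin{equation}\label{weights}
\tau=\sum_D\rho(D)(\tau)\,\lambda_D\qquad\text{for all }\tau\in\Z\Sigma.
\end{equation}
In particular $\Sigma\perp I$.

The next two lemmas are versions of results of \cite{L97} and \cite{Kn14a}. We include proofs because we need the exact multiplicities.

\begin{lemma}[Localization]\label{loc}
Let $S'\subset S$, with Levi subgroup $L$, and let $\eta$ vanish on $S'$ and be positive on $S\setminus S'$. The source $X'$ is a separable wonderful variety for the adjoint group of $L$, with spherical roots $\Sigma'=\Sigma\cap\Z S'$. The map $D\mapsto D\cap X'$ is a bijection from the colours moved by roots of $S'$ onto the colours of $X'$. It is compatible with the restriction of $\lambda_D$ and of $\rho(D)$.
\end{lemma}

\begin{proof}
We have $X'\cap X_0=(P^u\cap L)\times\Aff^{\Sigma'}$. A point of $X'$ fixed by $B^-\cap L$ is fixed by $B^-$, so it is $z$. Thus every $L$-orbit of $X'$ meets $X_0$, and the first assertion follows.

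The preimage of $X'\cap X_0$ in the affine bundle over $X'$ is $X_0$. Hence the colours of $X$ which meet this bundle are the pull-backs of the colours of $X'$. For any other colour $s_D$ has no zero on $X'$, so $\lambda_D\perp S'$. Finally, $t_\sigma$ is constant on the fibres of the bundle if $\sigma\in\Sigma'$.
\end{proof}

Any intersection of divisors $X_\sigma$ is also separable and wonderful.

\begin{lemma}\label{types}
Each $\al\in S\setminus I$ has one of the following types.
\begin{itemize}
\item[$(a)$] $\al\in\Sigma$, and $\al$ moves two colours. Both satisfy $\pair{\lambda_D}{\al}=\rho(D)(\al)=1$.
\item[$(2a)$] $2\al\in\Sigma$, and $\al$ moves one colour, with $\pair{\lambda_D}{\al}=2$. Here $p\neq2$.
\item[$(b)$] No multiple of $\al$ is in $\Sigma$, and $\al$ moves one colour, with $\pair{\lambda_D}{\al}=1$.
\end{itemize}
If two distinct roots move the same colour, then either both have type $b$, or both have type $a$ and their other colours are different.
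\end{lemma}

\begin{proof}
Localize in $\{\al\}$. If $\Sigma'=\emptyset$ we get $\PP^1$ and type $b$. Otherwise $\Sigma'=\{n\al\}$, and $X'$ is a rational surface whose closed orbit $Z'\cong\PP^1$ has self-intersection $2n$. A curve of negative self-intersection would be $L$-stable, so there is none. Hence $X'$ is $\PP^2$ or $\PP^1\times\PP^1$.

In $\PP^2$ the curve $Z'$ is a conic and the colour is a tangent line. This is type $2a$, and $p\neq2$ by separability. In $\PP^1\times\PP^1$ the two projections of $Z'$ are equivariant and nonconstant, hence bijective. So their degrees are powers of $p$, and so is their product $n$. By separability $n=1$. The colours are two fibres, and we get type $a$.

Suppose that $\al\neq\gamma$ move $D$, and that $\sigma\in\{\al,2\al\}$ is a spherical root. Then $\rho(D)(\sigma)>0$, while $\pair\sigma\gamma\leq0$. By \eqref{weights}, $\gamma$ moves a second colour $E$ with $\rho(E)(\sigma)<0$, and $\al$ does not move $E$. So $\gamma$ has type $a$, and by symmetry so has $\al$.
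\end{proof}

Let $\mathbf A$ be the set of colours moved by roots of type $a$.

\subsection{Spherical systems}

The spherical roots of complex wonderful varieties of rank one are listed in Table~\ref{T1} (\cite{A83}, \cite{Wa96}; see also \cite[\S1.1]{BL11}).

\begin{table}[ht]
\caption{Spherical roots for adjoint groups.}\label{T1}
\begin{tabular}{|r|l|l|l|}
\hline
 & Support & $\sigma$ & $I\cap\supp\sigma$\\
\hline
1 & $\mathsf A_1$ & $\al$ & $\emptyset$\\
2 & $\mathsf A_1$ & $2\al$ & $\emptyset$\\
3 & $\mathsf A_1\times\mathsf A_1$ & $\al+\al'$ & $\emptyset$\\
4 & $\mathsf A_n$, $n\geq2$ & $\al_1+\dots+\al_n$ & $\al_2,\dots,\al_{n-1}$\\
5 & $\mathsf B_n$, $n\geq2$ & $\al_1+\dots+\al_n$ & $\al_2,\dots,\al_{n-1}$\\
6 & $\mathsf B_n$, $n\geq2$ & $2\al_1+\dots+2\al_n$ & $\al_2,\dots,\al_n$\\
7 & $\mathsf B_3$ & $\al_1+2\al_2+3\al_3$ & $\al_1,\al_2$\\
8 & $\mathsf C_n$, $n\geq3$ & $\al_1+2\al_2+\dots+2\al_{n-1}+\al_n$ & $\al_3,\dots,\al_n$, possibly $\al_1$\\
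9 & $\mathsf D_n$, $n\geq3$ & $2\al_1+\dots+2\al_{n-2}+\al_{n-1}+\al_n$ & $\al_2,\dots,\al_n$\\
10 & $\mathsf F_4$ & $\al_1+2\al_2+3\al_3+2\al_4$ & $\al_1,\al_2,\al_3$\\
11 & $\mathsf G_2$ & $\al_1+\al_2$ & $\emptyset$\\
12 & $\mathsf G_2$ & $4\al_1+2\al_2$ & $\al_2$\\
\hline
13 & $\mathsf B_n$, $n\geq2$ & $\al_1+\dots+\al_n$ & $\al_2,\dots,\al_n$\\
14 & $\mathsf G_2$ & $2\al_1+\al_2$ & $\al_2$\\
\hline
\end{tabular}
\end{table}

\emph{How to read Table~\ref{T1}.} We call $\sigma$ \emph{admissible} for $I$ if $\sigma\perp I$ and the pair $(\sigma,I\cap\supp\sigma)$ occurs in the table. We put $\bar\sigma=\sigma$ in rows 1--12, and $\bar\sigma=2\sigma$ in rows 13--14.

\begin{definition}[Luna]
A \emph{spherical system} is a triple $(I,\Sigma,\mathbf A)$, where $I\subset S$, the set $\Sigma\subset\N S$ is linearly independent, and $\mathbf A$ is a finite set with a map $\rho\colon\mathbf A\to\Hom(\Z\Sigma,\Z)$. The following must hold for all $\sigma\in\Sigma$.
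\begin{itemize}
\item[(A1)] $\rho(D)(\sigma)\leq1$ for $D\in\mathbf A$, with equality only if $\sigma\in S$.
\item[(A2)] For $\al\in\Sigma\cap S$, exactly two elements of $\mathbf A$ take the value $1$ on $\al$. Their values on $\sigma$ add up to $\pair\sigma\al$.
\item[(A3)] Every element of $\mathbf A$ arises as in (A2).
\item[($\Sigma$1)] If $2\al\in\Sigma\cap2S$ and $\sigma\neq2\al$, then $\pair\sigma\al$ is even and nonpositive.
\item[($\Sigma$2)] If $\al,\gamma\in S$ are orthogonal and $\al+\gamma\in\Sigma$, then $\pair\sigma\al=\pair\sigma\gamma$.
\item[(S)] $\sigma$ is admissible for $I$.
\end{itemize}
\end{definition}

We will use the following result.

\begin{theorem}[{\cite[Theorem~1.2.3]{BP16}}]\label{complex}
Every spherical system is the triple of a wonderful $G$-variety over $\C$.
\end{theorem}

A \emph{wonderful scheme} over a ring $R$ is a smooth projective $G$-scheme over $R$, together with a $G$-stable relative normal crossing divisor with smooth components. Its geometric fibres are required to be wonderful, with this divisor as the complement of the open orbit. We can now state our results.

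\begin{theorem}\label{main}
Let $G$ be adjoint semisimple over an algebraically closed field of characteristic $p$, with $p\neq2$ unless $G$ is simply laced. Then $X\mapsto(I,\Sigma,\mathbf A)$ is a bijection from the $G$-isomorphism classes of separable wonderful $G$-varieties onto:
\begin{itemize}
\item[-] the set of all spherical systems, if $p\neq2$;
\item[-] the set of spherical systems with $\Sigma\cap2S=\emptyset$, if $p=2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{models}
Let $(I,\Sigma,\mathbf A)$ be a spherical system. Put $R=\Z$ if $G$ is simply laced and $\Sigma\cap2S=\emptyset$, and $R=\Z[1/2]$ otherwise. There is a wonderful scheme over $R$ all of whose geometric fibres are separable, with this spherical system.
\end{theorem}

\section{Reduction to a linear problem}

\subsection{The morphism defined by the colours}

Let $X$ be separable. Let $V_D$ be the dual of the Weyl module of highest weight $\lambda_D$. We regard $s_D$ as a linear form on $V_D$, and take a lowest weight vector $v_D$ with $s_D(v_D)=1$. Put $V=\bigoplus V_D$ and $v=\sum v_D$.

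A vector of weight $-\lambda_D+\tau$ in $V_D$ has \emph{depth} $\tau$. Write $V_\tau\subset V$ for the subspace of depth $\tau$, and $V^+=\bigoplus_{\tau\neq0}V_\tau$. Recall that $V^{U^-}=V_0=\bigoplus kv_D$.

Let $\mathbf P=\prod\PP(V_D)$, and let $\mathbf P_0=v+V^+$ be the open set where no $s_D$ vanishes. The point $v$ is the only $B^-$-fixed point of $\mathbf P$, so $G.\mathbf P_0=\mathbf P$.

The translates of the section $s_D$ have no common zero, since $s_D(z)\neq0$. They span a quotient of the Weyl module (\cite[II.2.13]{J03}). We obtain a $G$-morphism $\varphi=(\varphi_D)\colon X\to\mathbf P$ with $\varphi^{-1}(\mathbf P_0)=X_0$ and $\varphi(z)=v$.

For $x\in X_0$ we view $\varphi_D(x)$ as a vector on which $s_D$ equals $1$. The section $t_\sigma\prod s_D^{\rho(D)(\sigma)}$ is invariant, so
\begin{equation}\label{action}
t_\sigma(gx)=t_\sigma(x)\prod_D s_D\bigl(g\varphi_D(x)\bigr)^{-\rho(D)(\sigma)}
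\qquad\text{if }x,gx\in X_0.
\end{equation}

\begin{lemma}\label{finite}
The morphism $\varphi$ is finite. The $G$-variety $X$ is determined by the restriction $P^u\times\Aff^\Sigma\to\mathbf P_0$ of $\varphi$.
\end{lemma}

\begin{proof}
The map $X_0\to\mathbf P_0$ is proper and affine, and $G.\mathbf P_0=\mathbf P$. So $\varphi$ is finite, and $X$ is the normalization of $\mathbf P$ in $k(X_0)$. Let $a,a'$ be two lifts to $X$ of the action on $\mathbf P$. Then $g\mapsto a(g)^{-1}a'(g)x$ maps the connected group $G$ into a finite fibre of $\varphi$, so $a=a'$.
\end{proof}

\subsection{The slice and its equations}

For the rest of this section we assume:
\begin{itemize}
\item[(H)] if $p=3$, then $S$ has no component of type $\mathsf G_2$ with $\al_1\in I$ and $\al_2\notin I$.
\end{itemize}
Section~\ref{G2} shows that this is harmless. Apart from $y$, the objects defined below depend only on $k$ and on the \emph{numerical data} $(I,\Sigma,\lambda_D,\rho(D))$. In the statements not involving $y$ these data may come from a separable variety over another field, provided that $\Sigma\cap2S=\emptyset$ if $p=2$.

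\begin{lemma}\label{chain}
Let $I'\subset S$, and let $\beta\in\Phi^+\setminus\Z I'$ be nonsimple. There is $\delta\in S$ with $\beta-\delta\in\Phi^+\setminus\Z I'$ and $[f_\delta,e_\beta]\neq0$, unless $p=3$, $\beta=\al_1+\al_2$ in type $\mathsf G_2$, and $\al_1\in I'$.
\end{lemma}

\begin{proof}
Any simple root in $\supp\beta\setminus I'$ is joined to $\beta$ by a chain of roots whose successive differences are simple. By our assumption on $p$, the only bracket $[f_\delta,e_\beta]$ along such a chain which can vanish is $[f_{\al_1},e_{\al_1+\al_2}]=\pm3e_{\al_2}$. If $\al_1\notin I'$ we use $\delta=\al_2$ instead.
\end{proof}

For $\al\in S\setminus I$ we have $f_\al e_\al v=\pm\sum\pair{\lambda_D}\al v_D$, which is nonzero by Lemma~\ref{types}. Since $f_\delta e_\beta v=[f_\delta,e_\beta]v$, induction gives $e_\beta v\neq0$ for all $\beta\in\Phi^u$. Put
\[
W=V_0\oplus\bigoplus_{\beta\in\Phi^u}k\,e_\beta v.
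\]
Twist the action of $B^-$ on $V_D$ by $\lambda_D$, so that $V_\tau$ has weight $\tau$. Then $W$ is a $B^-$-submodule, and $W/V_0\cong\mathfrak g/\mathfrak p^-$.

Choose a complement $N\subset V^+$ of $W$, graded by depth, and let $\pr\colon V\to N$ be the projection. As in Lemma~\ref{cell}, the map
\[
P^u\times N\to\mathbf P_0,\qquad(n,w)\mapsto n(v+w),
\]
is an isomorphism. Let $\pi\colon\mathbf P_0\to N$ be the resulting projection. Its differential at $v$ is $\pr$.

We may take $\varphi^{-1}(v+N)$ as the slice $\Aff^\Sigma$ of Lemma~\ref{cell}. Then $\varphi(n,t)=n(v+y(t))$, and by $T$-equivariance
\[
y(t)=\sum_{\tau\in\N\Sigma\setminus\{0\}}y_\tau t^\tau,\qquad y_\tau\in N_\tau.
\]
Here $t^\tau$ is the monomial of weight $-\tau$. By Lemma~\ref{finite}, $y$ determines $X$.

Let $D\in\mathbf A$. Every root moving $D$ moves a second colour, so the same construction applies to $V'=\bigoplus_{E\neq D}V_E$, with the same group $P^u$. It gives $W'$, $N'$ and $\pi'$. We denote by $\pr_D$ the composite projection $V\to V'\to N'$.

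Define $\ell_\tau\colon N_\tau\to N\otimes k[U^-]$ by $\ell_\tau(w)(u)=\pr(uw)-w$. Write $\mu<\tau$ if $\tau-\mu\in\N\Sigma\setminus\{0\}$.

\begin{lemma}\label{equations}
There are polynomial maps $Q_\tau$ and $Q_{\tau,D}$ without constant term, depending only on the numerical data and on the chosen complements, such that
\begin{align}
\ell_\tau(y_\tau)&=Q_\tau\bigl((y_\mu)_{\mu<\tau}\bigr),\label{E}\\
\pr_D(y_\tau)&=Q_{\tau,D}\bigl((y_\mu)_{\mu<\tau}\bigr)
\qquad\text{if }D\in\mathbf A\text{ and }\rho(D)(\tau)>0.\label{F}
\end{align}
\end{lemma}

\begin{proof}
For $u\in U^-$ we have $\pi\bigl(u.(v+y(t))\bigr)=y(t')$. Here $u$ acts on $\mathbf P$, and $t'$ is given by \eqref{action}. Since $uv=v$, each $s_D\bigl(u(v_D+y_D(t))\bigr)$ has constant term $1$, so both sides expand as power series in $t$. Up to terms involving only the $y_\mu$ with $\mu<\tau$, the coefficient of $t^\tau$ is $\pr(uy_\tau)$ on the left and $y_\tau$ on the right. This gives \eqref{E}.

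The composite of $(\varphi_E)_{E\neq D}$ with $\pi'$ is regular on $X\setminus\bigcup_{E\neq D}E$. On $X_0$ its component of depth $\tau$ is $t^\tau$ times a constant vector. This vector equals $\pr_D(y_\tau)$ plus a polynomial in the $y_\mu$ with $\mu<\tau$. If $\rho(D)(\tau)>0$ then $t^\tau$ has a pole along $D$, so the vector is zero.
\end{proof}

\subsection{The linear parts}

Put $\TT_\tau=\ker\ell_\tau\cong\bigl((V/W)^{U^-}\bigr)_\tau$.

\begin{proposition}\label{tangent}
Let $\tau\in\N\Sigma\setminus\{0\}$ and $\TT_\tau\neq0$. Then one of the following holds.
\begin{enumerate}
\item $\dim\TT_\tau=1$, and $\tau$ is admissible for $I$ and lies in rows 1--12. In row 1 the root $\al$ has type $a$, and in row 2 it has type $2a$. In row 3 the two roots have type $b$ and move the same colour.
\item $p=3$, the support of $\tau$ has type $\mathsf G_2$ and does not meet $I$, and $\tau=n\al_1+\al_2$ with $n\geq3$.
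\end{enumerate}
\end{proposition}

\begin{proof}
If $\tau=n\al$, then $\dim V_\tau$ is the number of colours with $\pair{\lambda_D}\al\geq n$, and $\dim W_\al=1$. The claim follows from Lemma~\ref{types}. From now on $\supp\tau$ has at least two elements.

Represent a nonzero element of $\TT_\tau$ by $w\in V_\tau$. Call $(\delta,q)$, with $\delta\in S$, a \emph{step} if $\tau-q\delta\in\Phi^u$. The vector $f_\delta^{(q)}w$ lies in $W_{\tau-q\delta}$, which is a line for a step and zero otherwise. These vectors determine $w$, because $V^{U^-}=V_0$. Hence
\begin{equation}\label{count}
\dim\TT_\tau\leq\#\{\text{steps}\}-\dim W_\tau .
\end{equation}
Put $J=\supp\tau\setminus I$. Since $\tau\perp I$, every connected component of $\supp\tau$ meets $J$.

\emph{First case: $J=\{\al\}$.} We work in the irreducible root system spanned by $\supp\tau$, where $\tau$ is a positive multiple of $\omega_\al$. Let $\theta$ and $\theta_s$ be its highest root and its highest short root.

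If $(\delta,q)$ is a step with $\delta\in I$, then $\pair{\tau-q\delta}\delta=-2q$. So $q=1$, there is a double bond, and $\tau=\theta_s$.

If $(\al,q)$ is a step, then $\beta=\tau-q\al$ satisfies
\begin{equation}\label{labels}
\pair\beta\delta=-q\pair\al\delta\geq0\qquad\text{for all }\delta\in\supp\tau\setminus\{\al\}.
\end{equation}
Take for $\delta$ a neighbour of $\al$. By (H) and the assumption on $p$ we get $q=1$. Then either $\pair\beta\al<0$, so that $\tau$ is a root, or $\beta$ is dominant.

Suppose that $\tau$ is a root. If $\tau=\theta$, or if $\tau=\theta_s$ in type $\mathsf G_2$, the only step is $(\al,1)$. If $\tau=\theta_s$ in type $\mathsf B_n$, the only step is $(\al_n,1)$. In these cases \eqref{count} gives $\TT_\tau=0$. If $\tau=\theta_s$ in type $\mathsf C_n$ or $\mathsf F_4$, the steps are given by $\al_1,\al_2$, respectively $\al_3,\al_4$. We get rows 8 and 10, with $\dim\TT_\tau\leq1$.

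Suppose that $\tau$ is not a root. The only step is $(\al,1)$, so $\dim\TT_\tau\leq1$, and $\beta\in\{\theta,\theta_s\}$. Compare \eqref{labels} with the expressions of $\theta$ and $\theta_s$ in fundamental weights. The solutions with $\beta\neq\theta$ have $\tau=\theta$, which is excluded. Up to diagram automorphisms, the solutions with $\beta=\theta$ are
\[
(\mathsf B_n,\al_1),\quad(\mathsf B_3,\al_3),\quad(\mathsf D_n,\al_1),\quad(\mathsf G_2,\al_1),\quad(\mathsf A_2,\al_1),
\]
where $\mathsf D_3=\mathsf A_3$ is allowed. The first four give rows 6, 7, 9 and 12. In the last one $\al_1$ is adjacent to $I$, so it has type $b$. Then $V_\tau=0$, because $\tau=2\al_1+\al_2$ is not a depth in the three-dimensional module of $\mathsf A_2$.

\emph{Second case: $|J|\geq2$.} We claim that for every $\al\in S$ with $m=\pair\tau\al>0$, there is $\gamma\in S\setminus(I\cup\{\al\})$ such that
\begin{equation}\label{shape}
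\tau=\gamma+n\al,\qquad\text{or}\qquad
\tau=\beta+q\gamma\ \text{ with }\beta\in\Phi^u\cap\Z(I\cup\{\al\}).
\end{equation}
Such an $\al$ exists, so the claim implies $J=\{\al,\gamma\}$.

The module $(W+kw)/V_0$ defines a class in $H^1(B^-,\mathfrak g/\mathfrak p^-\otimes k_{-\tau})$. This class is nonzero, since otherwise $w$ could be changed modulo $W_\tau$ so as to be killed by all $f_\delta^{(q)}$. Let $\mathfrak q\supset\mathfrak p^-$ be the parabolic subalgebra attached to $I\cup\{\al\}$. Then
\[
H^1(B^-,\mathfrak q/\mathfrak p^-\otimes k_{-\tau})\neq0
\qquad\text{or}\qquad
H^1(B^-,\mathfrak g/\mathfrak q\otimes k_{-\tau})\neq0.
\]
The group $H^1(B^-,k_\mu)$ consists of additive characters of $U^-$, so it vanishes unless $-\mu=q\gamma$ with $\gamma\in S$. Filtering $\mathfrak q/\mathfrak p^-$ by weights, the first possibility gives the second alternative of \eqref{shape}.

For the second possibility, note that $\mathfrak g/\mathfrak q$ is a module for the minimal parabolic subgroup $P_\al^-\supset B^-$. Induction of $k_{-\tau}$ from $B^-$ to $P_\al^-$ vanishes in degree $0$. In degree $1$ it is a module $M$ with weights $-\tau+j\al$, $0<j<m$ (\cite[II.5.2]{J03}). The spectral sequence for induction and the tensor identity (\cite[I.4.5, I.4.8]{J03}) give
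\[
H^1(B^-,\mathfrak g/\mathfrak q\otimes k_{-\tau})=\Hom_{P_\al^-}(M^*,\mathfrak g/\mathfrak q).
\]
The image of a nonzero homomorphism contains a $B^-$-eigenvector, whose weight has the form $\tau-j\al$. By Lemma~\ref{chain} and (H), this weight is a simple root outside $I\cup\{\al\}$, or it is $\al_1+\al_2$ in type $\mathsf G_2$ with $\al=\al_1$. Either way we get the first alternative. This proves the claim, and three subcases remain.

\emph{The support consists of two orthogonal roots.} By \eqref{shape} we may name them so that $\tau=\gamma+n\al$. Write $f_\al^{(n)}w=c\,e_\gamma v$ and $f_\gamma w=c'e_\al v$, where $c'=0$ if $n>1$. Then $(c,c')$ determines $w$. The two operators commute, so
\[
c\pair{\lambda_D}\gamma=c'\pair{\lambda_D}\al\quad\text{in }k,\text{ for all }D.
\]
By Lemma~\ref{types} this forces $c=c'\neq0$ and $n=1$, and $\al,\gamma$ are of type $b$ with the same colour. This is row 3.

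\emph{The support consists of two adjacent roots.} Again write $\tau=\gamma+n\al$, and put $a=-\pair\gamma\al$. If $n=1$, then $\tau$ is a root with two steps, and we get row 4, 5 or 11. Let $n\geq2$, and suppose that we are not in case (2). If $n\leq a$, then $\tau$ is a root whose only step is $(\al,1)$, so $\TT_\tau=0$.

If $n>a$, then $\pair\tau\al\neq\pair\tau\gamma$. By Lemma~\ref{types} and \eqref{weights}, some colour $D$ is moved by $\gamma$ and not by $\al$. The $\al$-string of depths of $V_D$ through $\gamma$ ends at $\gamma+a\al$, so $w_D=0$. On the other hand $e_{\gamma+i\al}v_D\neq0$ for $0\leq i\leq a$, because $a!$ is invertible in $k$. Hence all $f_\al^{(q)}w$ vanish. Also $f_\gamma w\in W_{n\al}=0$. So $w=0$, a contradiction.

\emph{The support has at least three elements.} The second alternative of \eqref{shape} holds, and $S'=\supp\beta=\supp\tau\setminus\{\gamma\}$ is connected. We have
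\[
\pair\beta\delta=-q\pair\gamma\delta\quad(\delta\in S'\setminus\{\al\}),
\qquad\pair\beta\al>-q\pair\gamma\al,
\]
so $\beta$ is a dominant root of $S'$. If $\gamma\perp S'$, then \eqref{shape} applied to $\gamma$ would make $\supp\tau\setminus\{\al\}$ connected, which is false. So $\gamma$ has a neighbour $\delta\in S'$, and it is unique.

If $\delta=\al$, then $\pair\beta\al\geq2$. Hence $S'$ has type $\mathsf C$, $\beta=2\omega_\al$, and $q=-\pair\gamma\al=1$. This is row 8 with $\al_1\notin I$. If $\delta\neq\al$, then $\beta$ involves two fundamental weights. Hence $S'$ has type $\mathsf A$ with ends $\al,\delta$, and $q=-\pair\gamma\delta=1$. This is row 4 or 5. In each case $\tau$ is a root whose only steps are $(\al,1)$ and $(\gamma,1)$, so $\dim\TT_\tau\leq1$.
\end{proof}

\begin{lemma}\label{forget}
Let $D\in\mathbf A$. If $\tau$ is not a simple root moving $D$, then $\pr_D$ is injective on $\TT_\tau$.
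\end{lemma}

\begin{proof}
If $\tau$ is a multiple of a simple root, then $V_\tau=V'_\tau$ and the claim is clear. Otherwise, note that $W_\mu\to W'_\mu$ is bijective for $\mu\neq0$. So an element of the kernel has a representative $w\in V_\tau$ with zero image in $V'$. Each $f_\delta^{(q)}w$ lies in some $W_\mu$ with $\mu\neq0$, and has zero image in $V'$. Hence all these vectors vanish, and $w=0$.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{models}}

\subsection{Type $\mathsf G_2$ in characteristic three}\label{G2}

\begin{lemma}\label{three}
Let $p=3$, let $X$ be separable, and let $\{\al_1,\al_2\}$ be a component of $S$ of type $\mathsf G_2$.
\begin{enumerate}
\item If $\al_1\in I$ and $\al_2\notin I$, then no spherical root involves this component. Moreover $X$ is the product of a flag variety of $\mathsf G_2$ and a separable wonderful variety for the other factors of $G$.
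\item If $\al_1,\al_2\notin I$, then no spherical root equals $n\al_1+\al_2$ with $n\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\sigma\in\Sigma$ involves the component. We may assume $\Sigma=\{\sigma\}$. Since $\sigma\perp\al_1$, its part in the component is a multiple of $\theta=3\al_1+2\al_2$.

We first check that every extension of $B^-$-modules of $k_\tau$ by $\mathfrak g/\mathfrak p^-$ splits, for $\tau=n\sigma$ and $n\geq1$. Let $w$ be a lift of weight $\tau$. If $\tau$ has no step, then $w$ is $U^-$-fixed. Otherwise the step is unique, and there are two possibilities.
\begin{itemize}
\item[-] $\tau=\theta$, with step $(\al_2,1)$. Subtracting a multiple of $e_\theta$ makes $w$ fixed.
\item[-] $\tau=\theta+q\delta$ with $\delta$ outside the component. Then $f_\delta^{(q)}w=ce_\theta$ and $f_{\al_2}w=0$. These operators commute, so $c=0$.
\end{itemize}

Now let $C_n\cong\operatorname{Spec}k[t]/(t^n)$ be a $B^-$-stable subscheme at $z$, transversal to $Z$. Its transversal extensions of length $n+1$ form an affine space under $T_zZ\otimes k_{-n\sigma}$. By the vanishing of $H^1$ just proved, one of them is $B^-$-stable. We obtain a $B^-$-stable formal curve transversal to $Z$. Being $T$-stable, it is the germ of the graph $C\subset X_0$ of a polynomial map $\Aff^1\to P^u$. Then $\overline C\setminus C$ is a second $B^-$-fixed point of $X$, which is absurd.

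Let $X'$ be the localization in $S\setminus\{\al_2\}$. The maximal torus of $\mathsf G_2$ acts trivially on its cell. Hence the Levi subgroup of $P_1=P^-\cap\mathsf G_2$ acts trivially on $X'$, and so does the unipotent radical of $P_1$. The equivariant map $\mathsf G_2/P_1\times X'\to X$ is an isomorphism between the cells. So it is proper, \'etale and birational, hence an isomorphism.

(2) By localization we may assume $G=\mathsf G_2$, $\Sigma=\{\sigma\}$ and $\dim X=7$, where $\sigma=n\al_1+\al_2$. Both simple roots have type $b$. Since $\pair\sigma{\al_1}\neq\pair\sigma{\al_2}$, there are two colours, of weights $\omega_1$ and $\omega_2$.

As $\varphi$ is finite, $y\neq0$, so a positive multiple of $\sigma$ is a depth in $V$. The weights of the modules of dimensions $7$ and $14$ show that $n=3$, and that $\sigma$ is the only such multiple. We have $\pair{\omega_i}\sigma=1$, and $e_\sigma v_i$ spans the part of depth $\sigma$ of the $i$-th module. So
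\[
v+y(1)=(v_1+c_1e_\sigma v_1,\ v_2+c_2e_\sigma v_2),
\]
with $c_1\neq c_2$ because $y_\sigma\notin W$. The root subgroups of $\pm\sigma$ move this point of $\mathbf P$ to $([v_1],[s_\sigma v_2])$.

The weights $\omega_1$ and $s_\sigma\omega_2=\al_2$ are orthogonal. So the stabilizer of the last point contains $T$ and exactly four root subgroups. Its orbit has dimension $14-6=8>\dim X$, a contradiction.
\end{proof}

By axiom (S), no root of a spherical system involves a component as in (1). So such components split off as flag varieties on both sides of the classification. From now on we assume that there are none, and then (H) holds in every characteristic.

\subsection{The axioms}

\begin{proposition}\label{axioms}
Let $X$ be separable. Then $(I,\Sigma,\mathbf A)$ is a spherical system, and it determines the numerical data of $X$. Moreover $y_{\bar\sigma}$ spans the line $\TT_{\bar\sigma}$ for every $\sigma\in\Sigma$.
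\end{proposition}

\begin{proof}
Since $\varphi$ is finite, $y$ does not vanish on the axis of $\sigma$. Let $n$ be minimal with $y_{n\sigma}\neq0$. Equation \eqref{E} gives $y_{n\sigma}\in\TT_{n\sigma}$. Case (2) of Proposition~\ref{tangent} is excluded by Lemma~\ref{three}(2), so $n\sigma$ lies in rows 1--12.

Only rows 2, 6 and 12 are divisible in $\Z S$. In row 2 we have $2\al\in\Sigma$, so $n=1$. Thus $\sigma$ is admissible and $n\sigma=\bar\sigma$. This proves (S) and the last assertion.

Let $D\in\mathbf A$, and suppose that $\sigma$ is not a simple root moving $D$. Then $\pr_D(y_{\bar\sigma})\neq0$ by Lemma~\ref{forget}, while $y_\mu=0$ for $\mu<\bar\sigma$. By \eqref{F} we get $\rho(D)(\sigma)\leq0$. Together with Lemma~\ref{types} and \eqref{weights}, this proves (A1), (A2) and (A3). It also shows that
\begin{equation}\label{lambda}
\lambda_D=\sum_{\al\in\Sigma\cap S,\ \rho(D)(\al)=1}\omega_\al\qquad(D\in\mathbf A).
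\end{equation}

Axiom ($\Sigma$2) follows from the statement on row 3 in Proposition~\ref{tangent}. If $2\al\in\Sigma$, then $\pair\sigma\al$ is even by \eqref{weights}, and $\al\perp I$. By Table~\ref{T1}, $\pair\sigma\al\geq2$ is then possible only in rows 1--3. Rows 1 and 3 are excluded by the type of $\al$. This proves ($\Sigma$1).

It remains to see that two roots $\al\neq\gamma$ of type $b$ move the same colour only if they are orthogonal and $\al+\gamma\in\Sigma$. Localize in $\{\al,\gamma\}$. The resulting variety has a single colour $D$, so it is not the variety of Borel subgroups. Hence it has a spherical root $\sigma$, and $\pair\sigma\al=\pair\sigma\gamma$. By Table~\ref{T1} we have $\sigma=\al+\gamma$, in type $\mathsf A_1\times\mathsf A_1$ or $\mathsf A_2$.

In type $\mathsf A_2$ we would have a smooth fourfold with Picard group $\Z D$, containing the flag threefold $Z$ as an ample divisor. By Kempf vanishing and Serre duality, $H^i(Z,\mathcal O(-nZ))=0$ for $i=1,2$ and $n>0$. By the Grothendieck--Lefschetz theorem (\cite[XII, 3.6]{SGA2}), restriction to $Z$ is then an isomorphism of Picard groups. This is absurd, as $\Pic Z\cong\Z^2$.

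So the spherical system determines all the $\lambda_D$. By \eqref{weights} it also determines $\rho(D)$ for $D\notin\mathbf A$.
\end{proof}

\subsection{Uniqueness}

Let $\Lambda_\tau$ be the linear map on $N_\tau$ formed by the left hand sides of \eqref{E} and \eqref{F}.

\begin{lemma}\label{rigid}
If $\tau\in\N\Sigma\setminus\{0\}$ is not of the form $\bar\sigma$ with $\sigma\in\Sigma$, then $\Lambda_\tau$ is injective.
\end{lemma}

\begin{proof}
We may assume $\TT_\tau\neq0$, and apply Proposition~\ref{tangent}. Write $\tau$ as a sum of spherical roots. Each summand is orthogonal to $I$, so its support contains every element of $I$ adjacent to it. We first show that several cases cannot occur.
\begin{itemize}
\item[-] Suppose that $\supp\tau\setminus I=\{\al\}$. In the root system of $\supp\tau$ all summands are multiples of $\omega_\al$, so they are equal to a single $\sigma$. Proposition~\ref{tangent} then gives $\tau=\bar\sigma$.
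\item[-] In row 3 both roots have type $b$, so $\tau\in\Sigma$.
\item[-] In rows 4 and 5 with $n\geq3$ every summand involves $\al_2$. So there is only one, and $\tau\in\Sigma$.
\item[-] In row 8 with $\al_1\notin I$, every summand which is not a multiple of $\al_1$ involves $\al_n$. So there is exactly one such summand, equal to $\tau$ or $\tau-\al_1$. The latter is not in Table~\ref{T1}, so $\tau\in\Sigma$.
\end{itemize}

Two cases remain. The first is $\tau=\al+\gamma$ with $\al,\gamma\in\Sigma$ adjacent simple roots; we name them so that $\pair\tau\al>0$. The second is $\tau=n\al_1+\al_2$ in type $\mathsf G_2$, with $n\geq3$. There one summand is $\al_2$ or $\al_1+\al_2$, and it has odd pairing with $\al_1^\vee$. By ($\Sigma$1) the other summands equal $\al=\al_1$, and again $\pair\tau\al>0$.

In both cases $\al$ has type $a$, so by (A2) one of its colours $D$ satisfies $\rho(D)(\tau)>0$. Then $\pr_D$ is a component of $\Lambda_\tau$, and it is injective on $\TT_\tau$ by Lemma~\ref{forget}.
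\end{proof}

Let $X$ and $X'$ be separable, with the same spherical system. By Proposition~\ref{axioms} they have the same numerical data, so we can use the same complements for both. The vectors $y_{\bar\sigma}$ and $y'_{\bar\sigma}$ span the same line. After rescaling the coordinates $t_\sigma$ of $X'$, they are equal for all $\sigma$.

Lemmas~\ref{equations} and~\ref{rigid} now give $y_\tau=y'_\tau$ for all $\tau$, by induction. So $X\cong X'$ by Lemma~\ref{finite}. This proves the injectivity in Theorem~\ref{main}.

\subsection{Existence}

We prove Theorem~\ref{models}, which implies the surjectivity in Theorem~\ref{main}. Let $X$ be a complex variety with the given system (Theorem~\ref{complex}). Its numerical data satisfy the assumptions of Section~3 over an algebraic closure of every residue field of $R$.

\subsubsection*{Integrality}

Take the $R$-forms of the modules $V_D$. The vectors $e_\beta v$ are nonzero modulo every prime of $R$, and the same holds in each $V'$. So the complements $N$ and $N'$ can be chosen over $R$. The isomorphism $P^u\times N\cong\mathbf P_0$ and its analogues then hold over $R$. Hence the maps $\Lambda_\tau$, $Q_\tau$ and $Q_{\tau,D}$ are defined over $R$, compatibly with base change.

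The complex line $\TT_{\bar\sigma}$ is defined over $\Q$. After rescaling the $t_\sigma$, we may assume that each $y_{\bar\sigma}$ is a primitive vector of $N(R)$.

For every other $\tau$, Lemma~\ref{rigid} shows that $\Lambda_\tau$ is injective modulo every prime of $R$. As $R$ is principal, $\Lambda_\tau$ has an $R$-linear left inverse. By Lemma~\ref{equations} and induction, $y_\tau\in N(R)$ for all $\tau$.

By primitivity, some $R$-linear form on $N$ pulls back under $y$ to $t^{\bar\sigma}$, which is $t_\sigma$ or $t_\sigma^2$. So $y\colon\Aff^\Sigma_R\to N$ is finite. Therefore
\[
Y=P^u\times\Aff_R^\Sigma\longrightarrow\mathbf P_0,\qquad(n,t)\mapsto n(v+y(t)),
\]
is a finite morphism over $R$.

\subsubsection*{The model}

Let $\varphi\colon\XX\to\mathbf P$ be the normalization of $\mathbf P_R$ in the function field of $Y$. It is finite, so $\XX$ is projective over $R$. We have $\varphi^{-1}(\mathbf P_0)=Y$, and $\XX_\C=X$ by Lemma~\ref{finite}.

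The action of $G$ on $X$ is defined over $\Q$. Indeed, the $P^u$-coordinate of $gx$ is that of $g\varphi(x)$, and the other coordinates are given by \eqref{action}. Since $G\times_R\XX$ is normal and $\varphi$ is finite, the action extends to $\XX$.

The map $G\times Y\to\XX$ is smooth. It is surjective because $G.\mathbf P_0=\mathbf P$ in every fibre. Hence $\XX$ is smooth over $R$, with irreducible geometric fibres. The closure $\XX_\sigma$ of $X_\sigma$ is $G$-stable, and its preimage in $G\times Y$ is $\{t_\sigma=0\}$. So the $\XX_\sigma$ are smooth and form a relative normal crossing divisor.

Let $\XX_k$ be a geometric fibre. Every $G$-orbit meets $Y_k$, and each stratum of the divisor meets $Y_k$ in a single $B$-orbit. So $\XX_k$ is wonderful. The point $z=(1,0)$ is the only point above $v$, so it is fixed by $B^-$. The orbit map of $z$ restricts to an open immersion of $P^u$ into the closed orbit, so $G_z=P^-$. The normal weights at $z$ are the elements of $\Sigma$. Thus $\XX_k$ is separable, with the prescribed $I$ and $\Sigma$.

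\subsubsection*{The colours}

Let $D_k$ be the zero divisor of $s_D$ on $\XX_k$. Write $D_k=\sum n_{DE}E$, where $E$ runs over the colours of $\XX_k$. Then $\lambda_D=\sum_En_{DE}\lambda_E$. Every $E$ occurs in some $D_k$, since these divisors cover the complement of $Y_k$. By Lemma~\ref{types}, the sums $\sum_D\lambda_D$ and $\sum_E\lambda_E$ depend only on $I$ and $\Sigma$, so they are equal. Hence each $E$ occurs in exactly one $D_k$, with multiplicity one.

The formula for $\operatorname{div}t_\sigma$ holds on $\XX$, since it holds on the generic fibre and on $Y$. It follows that $\rho(E)=\rho(D)$ whenever $E\subset D_k$. Moreover $E$ is moved by a root of type $a$ if and only if $D\in\mathbf A$. In that case $\lambda_E=\lambda_D$ by \eqref{lambda}, so $D_k=E$. Therefore $\XX_k$ has the prescribed spherical system, and both theorems are proved.\qed

\section{Lifting to characteristic zero}

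We conclude by showing that separability is the exact condition for a wonderful variety to come from characteristic zero.

\begin{theorem}\label{lift}
Let $p>0$, with $p\neq2$ unless $G$ is simply laced. A wonderful $G$-variety $X$ over $k$ is separable if and only if it is the special fibre of a wonderful scheme over a discrete valuation ring of characteristic zero with residue field $k$.
\end{theorem}

\begin{proof}
If $X$ is separable, then by Theorems~\ref{main} and~\ref{models} it lifts to the Witt vectors of $k$.

Conversely, let $\XX$ be a lift, and let $\mathcal Z$ be the intersection of its boundary divisors. The $B^-$-fixed point of the generic fibre extends to a section of $\mathcal Z$ through $z$. The orbit map $G\to\mathcal Z$ is flat on fibres, hence flat. So the stabilizer of the section is flat, and it is the closure of its generic fibre, which is a standard parabolic subgroup. Thus $G_z$ is smooth.

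The normal weights along the section are constant, so the spherical roots of $X$ appear in Table~\ref{T1}. Hence $X$ is separable unless $p=2$ and $2\al\in\Sigma$ for some $\al\in S$.

Suppose that we are in this case. The localization in $\{\al\}$ and its description as $\PP^2$ or $\PP^1\times\PP^1$ use only the smoothness of $G_z$. This surface is the special fibre of a component of $\XX^\eta$, which is a smooth family with geometric generic fibre $\PP^2$. Since the self-intersection of the canonical class is constant, the surface is $\PP^2$, and its closed orbit is a smooth conic. In characteristic $2$ all tangent lines of a smooth conic pass through one point. This point is a second closed orbit, a contradiction.
\end{proof}

In particular, for $G$ simply laced the ring $R$ of Theorem~\ref{models} cannot be replaced by $\Z$ when $\Sigma\cap2S\neq\emptyset$.

Inseparable varieties already exist for $PGL(2)$. Let it act on $\PP^1\times\PP^1$, on the second factor through the $m$-th power of the Frobenius morphism, with $m\geq1$. The result is wonderful, with spherical root $p^m\al$. Examples of higher rank are given in \cite[\S2]{Kn14a}. To our knowledge the classification of such varieties remains open.

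\end{document}
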